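\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{eg}[thm]{Example}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\Qlb}{\overline{\mathbb{Q}}_\ell}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\bT}{\widehat{\mathbb{T}}}
\newcommand{\tG}{\widetilde{\Gamma}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\mc}{\mathcal}
\newcommand{\mr}{\mathrm}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\pHT}{\pi_{\mathrm{HT}}}
\DeclareMathOperator{\tr}{tr}

\title{On the Galois representations attached to automorphic forms of types $E_6$ and $E_7$}
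\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11F80, 11G18, 11R39}
\keywords{automorphic Galois representations, exceptional groups, Shimura varieties}

\begin{document}
\begin{abstract}
We attach $E_6$-valued Galois representations to the cohomological cuspidal automorphic representations of the octonionic form of $\mr{PGL}_3$ over a totally real field. This group of type $E_6$ has no discrete series and no Shimura variety. We deduce the result from a construction of Galois representations, valued in the dual group, for all Hecke eigensystems in the coherent cohomology of the adjoint Shimura varieties of types $E_6$ and $E_7$. The prime $\ell$ is arbitrary, irregular weights are allowed, and no local hypothesis is imposed.
\end{abstract}
\maketitle

\section{Introduction}

The Galois representations attached to an automorphic representation of a reductive group should take values in its dual group. The precise conjecture is due to Buzzard and Gee \cite{BG}, and an earlier form, for groups compact at infinity, to Gross \cite{Gro}. The model for most known cases is a group with a functorial transfer to $\mr{GL}_N$. One starts from an $N$-dimensional Galois representation and tries to move it into the dual group, as Patrikis \cite{Pat} does for general spin groups. Kret and Shin \cite{KS1,KS2} go further, under a Steinberg hypothesis, by finding spin representations in Shimura varieties of abelian type. In types $E_6$ and $E_7$ no transfer to $\mr{GL}_N$ is known, and the Shimura varieties have no known moduli interpretation. This paper constructs the Galois representations for such groups. There are three main points.
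\begin{itemize}
\item We treat all cohomological cuspidal representations of the inner form of $E_6$ whose real points are $E_{6(-26)}$ (Theorem \ref{octonion}). This is an exceptional analogue of the theorem of Harris--Lan--Taylor--Thorne \cite{HLTT} and Scholze \cite{Sch} for $\mr{GL}_N$. As there, no self-duality is assumed.
\item We treat all eigensystems in the coherent cohomology of exceptional Shimura varieties (Theorem \ref{hermitian}). These include holomorphic cusp forms of every weight on the exceptional domains, and non-degenerate limits of discrete series.
\item To make the necessary congruences, we construct substitutes for Hasse invariants at an arbitrary prime, with no use of abelian varieties (Proposition \ref{hasse}).
\end{itemize}

We use the integral models of Bakker--Shankar--Tsimerman \cite{BST} and Madapusi--Youcis \cite{MY}, but we do not count their points. A congruence relation (\S\ref{sec:ES}), together with Hodge--Tate weights, produces the Galois representations of a special class of forms. That class turns out to be $\ell$-adically dense, first on a definite group (\S\ref{sec:def}) and then in coherent cohomology (\S\ref{sec:coh}). The group $E_{6(-26)}$ is reached through the boundary of the $E_7$ Shimura variety (\S\ref{sec:oct}). Each section indicates the origin of the methods it adapts.

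We next fix terminology. Let $F$ be a totally real field, $\ell$ a prime, and $\iota\colon\Qlb\xrightarrow{\sim}\mathbb{C}$ an isomorphism, which we suppress. Let $G/F$ be an adjoint absolutely simple group of type $E_6$ or $E_7$, and let $L/F$ be the smallest extension over which $G$ is of inner type. Thus $L=F$ for $E_7$, and $[L:F]\le 2$ for $E_6$. The dual group $G^\vee$ is simply connected, with maximal torus $T^\vee$ and Weyl group $W$. We write $\varrho$ for the half-sum of the positive roots of $G$. Put
\[
(n,d)=(27,16)\ \text{ for } E_6,\qquad (n,d)=(56,27)\ \text{ for } E_7.
\]
Let $r\colon G^\vee\hookrightarrow\mr{GL}_n$ be a minuscule representation, $\Omega$ its set of weights, and $\varepsilon\in G^\vee$ the central element with $r(\varepsilon)=(-1)^d$.

The letter $S$ denotes a finite set of places of $F$ containing those above $\ell\infty$ and those where $G$ or the level is ramified. Let $\mc P_S$ be the set of places of $L$ outside $S$ that are split over $F$; it has density one. For $w\in\mc P_S$ above $v$, the group $G$ is split over $L_w=F_v$. Let $\mc O$ be the ring of integers of a finite extension of $\Q_\ell$ containing the square roots of all elements of $\Z_\ell^\times$. Let $\TT$ be the tensor product over $\mc O$ of the spherical Hecke algebras at these places $v$. An \emph{eigensystem} $c\colon\TT\to\Qlb$ has unitarily normalized Satake parameters $s_w(c)\in G^\vee(\Qlb)$. For a virtual character $f$ of $G^\vee$, we write $f_w\in\TT$ for the operator with eigenvalues $f(s_w(c))$.

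Let $\Gamma_S$ be the Galois group of the maximal extension of $L$ unramified outside $S$, and $\chi$ the cyclotomic character. Put
\[
\tG_S=\{(\gamma,z)\in\Gamma_S\times\mc O^\times: z^2=\chi(\gamma)^{-1}\}.
\]
We regard $z$ as a character of this double cover, and write $-1=(1,-1)$. Let $\Fr_w\in\tG_S$ be the lift of a geometric Frobenius with $z(\Fr_w)=q_w^{1/2}$. The elements $\pm\Fr_w$, for $w\in\mc P_S$, are dense.

\begin{defn}\label{def}
An eigensystem $c$ \emph{has a Galois representation outside $S$} if there is a continuous semisimple homomorphism $\rho\colon\tG_S\to G^\vee(\Qlb)$ with $\rho(-1)=\varepsilon$ such that, for every $w\in\mc P_S$, the semisimple part of $\rho(\Fr_w)$ is $G^\vee$-conjugate to $s_w(c)$.
\end{defn}

For $E_6$, such a $\rho$ is a representation of $\Gamma_S$. For $E_7$, the twist $z^{27}\rho$ is a representation of $\Gamma_S$ in $\Gm\cdot G^\vee\subset\mr{GL}_{56}$, which is the $C$-group of \cite{BG}.

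\section{Galois representations for exceptional groups}

Let $\mathbb{O}$ be the totally definite octonion algebra over $F$, and $J$ the Albert algebra of Hermitian $3\times3$ matrices over $\mathbb O$. Let $M$ be the group of similitudes of the cubic norm of $J$, and put $H=M/\Gm$. This is an adjoint group of inner type $E_6$. It is split at all finite places and is $E_{6(-26)}$ at all real places. There it has absolute rank $6$, while its maximal compact subgroup $F_4$ has rank $4$, so it has no discrete series.

\begin{thm}\label{octonion}
Let $\pi$ be a cuspidal automorphic representation of $H(\A_F)$ that is cohomological for some algebraic representation of $H$. For every $\ell$ and $\iota$ there is a continuous homomorphism
\[
\rho_{\pi,\iota}\colon\mr{Gal}(\overline F/F)\to H^\vee(\Qlb)=E_6^{\mr{sc}}(\Qlb)
\]
with the following property. For all but finitely many $v$, it is unramified at $v$, and the semisimple part of $\rho_{\pi,\iota}(\mr{Frob}_v)$ is $H^\vee$-conjugate to the Satake parameter of $\pi_v$.
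\end{thm}

Now suppose that $G$ is compact or Hermitian at each real place. Then $\mr{Res}_{F/\Q}G$ has Shimura varieties $\Sh_K$, which are finite sets if $G$ is compact at every real place. For neat $K$, let $X_K$ be a smooth projective toroidal compactification. Write $\mc V^{\mr{sub}}$ for the subcanonical extension of an automorphic vector bundle $\mc V$, and $V_\lambda$ for the local system of highest weight $\lambda$.

\begin{thm}\label{hermitian}
Let $G$ be compact or Hermitian at each real place, and fix $\ell$, $\iota$ and a level $K^\ell$ away from $\ell$. There is a finite set $S$ such that every eigensystem occurring in one of
\[
H^i(X_K,\mc V^{\mr{sub}}),\qquad H^i_c(\Sh_K,V_\lambda),\qquad H^i(\Sh_K,V_\lambda),
\]
for any $i$, $\mc V$, $\lambda$ and neat $K=K^\ell K_\ell$, has a Galois representation outside $S$.
\end{thm}

\begin{eg}
A cuspidal representation whose archimedean component is a discrete series, or a non-degenerate limit of discrete series, contributes to some $H^i(X_K,\mc V^{\mr{sub}})$ \cite{Har}. So does every holomorphic cusp form. Taking $F=\Q$ and $G(\mathbb R)=E_{7(-25)}$, we obtain for every cuspidal eigenform on the exceptional tube domain a $56$-dimensional representation of $\mr{Gal}(\overline\Q/\Q)$. Its Euler factors are, at almost all primes and up to a shift, those of the degree $56$ $L$-function.
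\end{eg}

\begin{rmk}
These theorems give the existence and unramified compatibility predicted in \cite{BG}. We do not prove that the representations are de Rham, and the set $S$ is not effective. For the outer forms of $E_6$ in Theorem \ref{hermitian} we obtain a representation of $\mr{Gal}(\overline F/L)$, and do not extend it to $\mr{Gal}(\overline F/F)$.
\end{rmk}

\section{Transfer between inner forms}\label{sec:transfer}

In this section all groups are compact or Hermitian at the real places. Let $u$ be a finite place. Call $f\in C_c^\infty(G(F_u))$ \emph{stable cuspidal} if its strongly regular orbital integrals vanish off the elliptic set and are constant on stable classes. Let $e_\psi$ denote the idempotent attached to a smooth character $\psi$ of a compact open subgroup $U$. We call $(U,\psi)$ a \emph{stable type} if there are characters $\psi_1=\psi,\psi_2,\dots,\psi_k$ of $U$ and numbers $a_j>0$ such that $\sum a_je_{\psi_j}$ is stable cuspidal. The next lemma is a stable version of the construction in Beuzart-Plessis's appendix to \cite{FiS}.

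\begin{lemma}\label{types}
There are stable types $(U,\psi)$ with $U$ arbitrarily small.
\end{lemma}
\proof
Choose a non-zero $\phi\ge0$ in $C_c^\infty(\mathfrak g(F_u))$, supported on the regular elliptic set, whose orbital integrals are constant on stable classes. To do so, add bump functions around representatives of the classes in one stable class. The Fourier transform $\hat\phi$ is cuspidal, because Fourier transform commutes with constant terms. Its orbital integrals are again constant on stable classes. Indeed, the kernel representing Fourier transforms of orbital integrals is symmetric \cite{Wa1}, and Fourier transform preserves stable distributions (\cite[Corollaire 1.6]{Wa2}, unconditional by \cite{Ngo}).

Write $\phi$ as a positive combination of characteristic functions of cosets $Y_j+\mathfrak L$ of a lattice, and replace $\phi(Y)$ by $\phi(\varpi_u^mY)$. Then $\hat\phi$ is a positive combination of the additive characters of $\varpi_u^m\mathfrak L^\perp$ defined by the elements $\varpi_u^{-m}Y_j$. For large $m$, the Campbell--Hausdorff formula shows that $U=\exp(\varpi_u^m\mathfrak L^\perp)$ is a group and that these functions are characters of $U$. Take $\hat\phi\circ\log$.
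\endproof

Let $\delta$ be a discrete series with infinitesimal character $\lambda+\varrho$, where $\lambda$ is dominant for the chamber of $\delta$. Call $\delta$ \emph{good} if $\lambda$ is orthogonal to no non-compact root. A pseudo-coefficient $f_\delta$ then has trace zero on every other irreducible unitary representation. For such a representation with the same infinitesimal character is an $A_{\mathfrak q}(\lambda)$ \cite{SR}. If $\delta$ occurs in its character, then $\mathfrak q$ is standard for the chamber of $\delta$ and the roots of its Levi factor are orthogonal to $\lambda$. So that factor is compact and $A_{\mathfrak q}(\lambda)=\delta$.

Since $G$ is adjoint, it has inner forms with any prescribed behaviour at infinity that agree with $G$ at all finite places other than $u$ \cite[Proposition 2.6]{Kot}.

\begin{prop}\label{transfer}
Let $G_1,G_2$ be inner forms of one another, identified at the finite places other than $u\in S$. Let $K^u$ be a level away from $u$ that is an Iwahori subgroup at some place $v_0\ne u$ where the groups are split. Let $\pi$ be a cuspidal representation of $G_1(\A_F)$ with $K^u$-fixed vectors, such that $\pi_u$ contains a stable type and $\pi_\infty$ is a good discrete series $\delta_1$. Let $\delta_2$ be a good discrete series for $G_2$ with the same infinitesimal character. Then there is a cuspidal representation $\pi'$ of $G_2(\A_F)$ with $K^u$-fixed vectors, with $\pi'_\infty=\delta_2$, and with the same eigensystem as $\pi$.
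\end{prop}
\proof
Let $f_{1,u}=\sum a_je_{\psi_j}$ be the function attached to the type. By \cite[Proposition 3.5]{Ar3}, there is a stable cuspidal function $f_{2,u}$ on $G_2(F_u)$ with the same stable orbital integrals. At $v_0$ take the characteristic function of $ItI$, where $I$ is the Iwahori subgroup and $t$ is a strictly dominant element of a split maximal torus. This double coset consists of strongly regular elements. At infinity take $f_{\delta_i}$. At the other places take an element of $\TT$ times the characteristic function of the level. Call the resulting functions $f_1$ and $f_2$.

They are cuspidal at two places and have regular infinitesimal character. So the trace formula equates the trace of $f_i$ on the discrete spectrum with a sum of strongly regular elliptic orbital integrals \cite[\S7]{Ar1}, \cite[\S3]{Ar2}. Pre-stabilization \cite{Lgl} rewrites this as
\[
\tau(G_i)\sum_{\gamma_0}\ \sum_{\kappa\in\mathfrak K(T_{\gamma_0}/F)}O^\kappa_{\gamma_0}(f_i).
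\]
Only $\gamma_0$ elliptic at $u$ contribute. For these, $\mathfrak K(T_{\gamma_0}/F)$ injects into its local analogue at $u$. Hence the terms with $\kappa\ne1$ vanish, $f_{i,u}$ being stable cuspidal. The stable orbital integrals of $f_{\delta_1}$ and $f_{\delta_2}$ are proportional, so the two traces agree up to a non-zero constant.

Both traces are finite linear combinations of eigensystems. On $G_1$, every representation has non-negative trace against $f_{1,u}$, and $\pi_u$ has positive trace. The trace at $v_0$ is a fixed positive function of $t$ times the sum of the values at $t$ of the unramified characters in the Jacquet module. So the coefficient of the eigensystem of $\pi$ is, up to that function, a non-empty positive combination of characters of $t$. It is non-zero for some strictly dominant $t$. The eigensystem therefore occurs for $G_2$, in a discrete representation $\pi'$ with $\pi'_\infty=\delta_2$. As $\delta_2$ is tempered, $\pi'$ is cuspidal.
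\endproof

From now on $u$ is a place above $\ell$. We shrink $K^\ell$ so that it is Iwahori at one split place $v_0$ where it was hyperspecial, and we put $v_0$ in $S$. No eigensystem is lost in this way.

\section{The congruence relation}\label{sec:ES}

Here $G$ is Hermitian at one real place and compact at the others. Then $\Sh_K$ has dimension $d$ and reflex field $L$. Let $\mu$ be its Hodge cocharacter. Put
\[
P_w(Y)=\prod_{\nu\in\Omega}\bigl(Y-q_w^{d/2}\nu\bigr)\in\TT[Y],
\]
where we use the Satake isomorphism at $w$. For $E_6$ there are two possibilities for $r$. The one we need is specified in (M3) below, and Definition \ref{def} does not depend on this choice.

\begin{prop}\label{ES}
Fix $K^\ell$, and let $S$ be large enough. For all sufficiently small $K_\ell$ and all $\lambda$, the representation $H^*_c(\Sh_{K,\overline L},V_\lambda)$ is unramified outside $S$, and $P_w(\mr{Frob}_w)$ is nilpotent on it for all $w\in\mc P_S$.
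\end{prop}

The proof follows the classical plan of treating the ordinary locus and showing that the rest is too small; compare \cite{Wed,Bul,Lee}. We recall what we need from \cite[\S\S1.1, 1.2, 1.4, 3.6, 7.4]{MY}; see also \cite{BST}. Fix a base level $K_\ell$. The following hold at all places $w$ of $L$ above all but finitely many primes $p$.
\begin{itemize}
\item[(M1)] $\Sh_K$ has a smooth model $\mc S$ over $\mc O_{L_w}$, obtained by spreading out. It is the complement of a relative normal crossings divisor in a smooth projective scheme, and its canonical bundle is ample. The covers of deeper level at $\ell$ extend to finite \'etale covers of $\mc S$, which also satisfy (M2) and (M3).
\item[(M2)] The $p$-adic completion of $\mc S$ has a formally \'etale map to the stack $\mr{BT}_\infty$ of apertures of type $\mu$, whose \'etale realization is the canonical $p$-adic local system. The maps to the smooth truncations $\mr{BT}_m$ are smooth. A point over a $p$-adic field extends to $\mc S$ if and only if its Galois representation is potentially crystalline. In that case $D_{\mr{cris}}$ is the isocrystal at its reduction.
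\item[(M3)] Let $w\in\mc P_S$ lie above $v$. Over the ordinary locus, the $G(\mc O_v)$-local system has a reduction to a parabolic $Q=M_QN_Q$ of type $\mu$, corresponding to the slope filtration. Let $t_\mu=\mu(p)^{\pm1}$ be the central element of $M_Q$ with $t_\mu^{-1}N_Q(\mc O_v)t_\mu\subset N_Q(\mc O_v)$. We take $\Omega$ to be the Weyl orbit of its cocharacter. For points $x$ trivialized compatibly with the reduction, $x\mapsto xt_\mu$ is the generic fibre of an endomorphism $\Phi$ of the formal ordinary locus \cite[Lemma 7.4.10]{MY}. Each ordinary point over a finite field has a canonical lift, which is a special point and whose aperture comes from $M_Q$.
\end{itemize}
Fix $w\in\mc P_S$, with residue field $k$ of order $q$.

\begin{lemma}\label{dominant}
Let $\mc C\subset\mc S\times\mc S$ be the closure of a Hecke correspondence at $v$. Then $\mc C$ is proper over each factor, and every irreducible component of $\mc C_k$ dominates a component of the first factor.
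\end{lemma}
\proof
Take the closure with one factor compactified. By flatness, each closed point of its special fibre lifts to the integers of a $p$-adic field. The two resulting points of $\Sh_K$ have isomorphic rational Galois representations. By (M2), both extend to $\mc S$, and their reductions lie in the same Newton stratum $\mc S^b$. This proves properness.

By \cite[Theorem 3.1]{Zhu}, the affine Deligne--Lusztig variety $X_\mu(b)$ has dimension
\[
e(b)=\langle\varrho,\mu-\nu_b\rangle-\tfrac12\mr{def}(b).
\]
We need two estimates.

First, $\dim\mc S^b\le e(b)+\langle2\varrho,\nu_b\rangle$. Over a perfect ring an aperture is a shtuka, given locally by $g\mu(p)$ with $g$ integral, and $g\bmod p^m$ gives a smooth chart of the perfection of $\mr{BT}_m$. For large $m$, the $\sigma$-conjugacy class of $g\mu(p)$ depends only on this truncation. The locus where the class is $b$ has codimension $d-e(b)-\langle2\varrho,\nu_b\rangle$ by \cite[Theorem 2.23]{He}; see also \cite{Tak}. Now use the smoothness in (M2).

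Second, a proper irreducible subvariety $Y\subset\mc S^b$ has dimension at most $e(b)$. Replace $Y$ by the perfection of its normalization. The trivializations of the isocrystal form a pro-\'etale torsor \cite[Theorem I.2.1]{FaS}. Since $Y$ is normal, this torsor has a section over a profinite \'etale cover $Y'$. The shtuka then defines a map $Y'\to X_\mu(b)$. By the Kodaira--Spencer isomorphism, which follows from (M2), the canonical bundle of $\mc S$ is determined by the Hodge filtration. So on $Y'$ it is pulled back from $X_\mu(b)$. The map and this identification descend to a finite \'etale cover of $Y$. On that proper cover an ample bundle is a pullback from $X_\mu(b)$, so the map has finite fibres.

A component of $\mc C_k$ has dimension $d$. If its image in the first factor lies generically in $\mc S^b$, the two estimates, applied to the image and to the fibres, give
\[
d\le 2e(b)+\langle2\varrho,\nu_b\rangle=d-\mr{def}(b).
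\]
So $\mr{def}(b)=0$. As $G$ is split at $v$, this means that $b$ is represented by $\mu'(p)$ for a dominant cocharacter $\mu'\le\mu$. As $\mu$ is minuscule, $\mu'=\mu$. Thus $b$ is ordinary and $e(b)=0$, and the image has dimension $d$.
\endproof

\begin{proof}[Proof of Proposition \ref{ES}]
We first check that $\Phi$ reduces to the $q$-Frobenius. Let $y$ be a canonical lift. Its Galois representation takes values in $M_Q$, with central Hodge--Tate cocharacter of type $\mu$. By the reciprocity law for special points, this is also the Hodge cocharacter of the special point, up to a universal sign. That cocharacter is therefore defined over $L_w$. The reciprocity law now says that a Weil element with Artin symbol $p$ acts on $y$ by $t_\mu^{\pm1}$. Hence $\Phi=\mr{Frob}^{\pm1}$ on all closed ordinary points, with a fixed sign. The minus sign is impossible, since Frobenius is not invertible on a variety of positive dimension.

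Now take any point $x$ with ordinary reduction, trivialized compatibly with $Q$. For $g\in G(F_v)$, let $[g]$ be the reduction of $xg$. The slope filtration is invariant under isogeny, so
\[
[gt_\mu]=\mr{Frob}\,[g]\qquad\text{for } g\in Q(F_v).
\]
For $g'\in N_Q(F_v)$ and large $j$ we have $gg't_\mu^j\in gt_\mu^jN_Q(\mc O_v)$. As Frobenius is injective on points, $[gg']=[g]$. So $g\mapsto[g]$ factors through
\[
N_Q(F_v)\backslash G(F_v)/G(\mc O_v)=M_Q(F_v)/M_Q(\mc O_v),
\]
and it turns $t_\mu$ into Frobenius.

Write $P_w=\sum h_iY^i$. The element $\sum_i\sum_gh_i(g)\,t_\mu^ig$ of the free module on this quotient is zero. Indeed, it lies in the spherical Hecke algebra of $M_Q$, and its Satake transform is $P_w(q^{d/2}\nu)$ for the weight $\nu$ corresponding to $t_\mu$. Let $\mc C_i$ be the special fibre of the cycle defined by $h_i$. We have shown that the $d$-cycle
\[
\sum_i(1\times\mr{Frob}^i)_*\,\mc C_i
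\]
has zero fibre over a general closed point of the first factor. By Lemma \ref{dominant}, the cycle is zero.

By (M1), compactly supported cohomology with coefficients $\Z/\ell^m$ is unramified and commutes with specialization, at every deeper level at $\ell$. Proper correspondences act through their cycle classes, which also commute with specialization. So $P_w(\mr{Frob}_w)$ kills all these groups. A lattice in $V_\lambda$ becomes constant modulo $\ell^m$ at some deeper level. By the Hochschild--Serre spectral sequence, $P_w(\mr{Frob}_w)^{2d+1}$ kills its cohomology modulo $\ell^m$ for every $m$. This finishes the proof.
\end{proof}

\section{Construction of Galois representations for definite groups}\label{sec:def}

Proposition \ref{ES} confines the Frobenius eigenvalues to a set of $n$ numbers. We first show that, in sufficiently general weight, this already produces a homomorphism into $G^\vee$.

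\subsection{Recognizing the dual group}
Embed $T^\vee$ in $D=\Gm^\Omega$ by means of the weights. For a map $\varphi\colon\Omega\to\Omega$, put
\[
T_\varphi=\{s\in T^\vee:(\varphi(\nu)(s))_{\nu\in\Omega}\in T^\vee\}.
\]
This closed subgroup equals $T^\vee$ exactly when $\varphi$ extends to a linear map.

\begin{lemma}\label{rigid}
A linear map $\varphi$ with $\varphi(\Omega)\subset\Omega$ belongs to $W$.
\end{lemma}
\proof
The quadratic form $|\varphi x|^2-|x|^2$ vanishes on $\Omega$. Let $B$ be its bilinear form, and let $\alpha,\beta$ be orthogonal roots. The weights with $\langle\nu,\alpha^\vee\rangle=1$ form the standard representation of the system $\alpha^\perp$, which has type $A_5$ or $D_6$. So some weight is orthogonal to neither $\alpha$ nor $\beta$. After changing their signs, we find four weights $\nu$, $\nu+\alpha$, $\nu+\beta$, $\nu+\alpha+\beta$, and hence $B(\alpha,\beta)=0$.

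The roots orthogonal to $\alpha$ span a hyperplane, so every root is an eigenvector of $B$. The root system is irreducible, so $B$ is a multiple of the inner product, and thus $B=0$. Therefore $\varphi$ is an isometry permuting $\Omega$. It preserves the root lattice and so the roots. Finally, an automorphism of the root system lies in $\pm W$, and $-1$ lies in $W$ for $E_7$ and does not preserve $\Omega$ for $E_6$.
\endproof

Consider the following finitely many proper subgroups of $T^\vee$: the $T_\varphi$ with $\varphi\notin W$, and the kernels of the non-zero characters $n!\,(\nu_1-\nu_2-\nu_3+\nu_4)$ with $\nu_i\in\Omega$. Call an element or a cocharacter of $T^\vee$ \emph{generic} if it lies in none of them. Call an element of $G^\vee$ generic if its semisimple part is. A generic element has $n$ distinct eigenvalues, no ratio of which is a root of unity of order at most $n$. The definition gives:
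\begin{equation}\label{contain}
\parbox{0.85\textwidth}{if every eigenvalue of $r(t)$ is an eigenvalue of $r(s)$, and one of $s,t\in T^\vee$ is generic, then $s$ and $t$ are $W$-conjugate.}
\end{equation}
Fix a non-zero virtual character $\Delta$ of $G^\vee$ that vanishes at all non-generic elements.

\begin{prop}\label{recognize}
Given $S$, there is a finite set $\Sigma\subset\mc P_S$ with the following property. Let $c$ be an eigensystem with $c(\Delta_w)\ne0$ for all $w\in\Sigma$. Let $R$ be a continuous semisimple representation of $\tG_S$ over $\Qlb$, with $R(-1)=(-1)^d$ and algebraic monodromy group $\mc H$. Assume:
\begin{enumerate}
\item for $w\in\mc P_S$, every eigenvalue of $R(\Fr_w)$ is an eigenvalue of $r(s_w(c))$;
\item $\mc H$ has a cocharacter whose weights include all $\langle\nu,\xi\rangle$, $\nu\in\Omega$, for some generic cocharacter $\xi$.
\end{enumerate}
Then there is a continuous $\rho\colon\tG_S\to G^\vee(\Qlb)$, with $\rho(-1)=\varepsilon$, which takes generic values on a dense open set. Moreover, the semisimple part of $\rho(\Fr_w)$ is conjugate to $s_w(c)$ whenever one of the two is generic.
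\end{prop}
\proof
Let $\mc T$ be a maximal torus of $\mc H^0$ containing the given cocharacter. Consider the elements of $\mc H$ whose eigenvalues are among those of some element of $r(G^\vee)$. They form a constructible, conjugation-invariant set, which is dense by (1). If $y\in\mc H$ centralizes $\mc T$, then the conjugates of $y\mc T$ are dense in $y\mc H^0$. So this set is dense in $y\mc T$.

\emph{The torus.} Take $y=1$. Then $\mc T$ has at most $n$ weights on $R$, and by (2) it has exactly $n$. Label the weight spaces $R_\nu$ so that the given cocharacter acts on $R_\nu$ with weight $\langle\nu,\xi\rangle$. Let $D$, and so $T^\vee$, act by scalars on the $R_\nu$. A general element of $\mc T\subset D$ lies in $\sigma(T^\vee)$ for some permutation $\sigma$ of $\Omega$. Hence $\mc T\subset\sigma(T^\vee)$ for a single $\sigma$. Since $\mc T$ contains the generic cocharacter $\xi$, we have $\sigma\in W$ and $\mc T\subset T^\vee$.

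Now let $y$ be any element centralizing $\mc T$. It is semisimple. It is scalar on each $R_\nu$, since otherwise a general element of $y\mc T$ would have more than $n$ eigenvalues. As before, $y\mc T\subset\sigma(T^\vee)$ for some $\sigma$. Then $\mc T\subset\sigma(T^\vee)$, so $\sigma\in W$ and $y\in T^\vee$.

\emph{The roots.} A root vector of $\mc H^0$ maps some $R_\nu$ non-trivially to some $R_{\nu'}$. Since $\xi$ is generic, the difference $\beta=\nu'-\nu$ does not depend on the pair. So $T^\vee$ normalizes $\mc H^0$, and $\mc H'=\mc H^0T^\vee$ is a connected reductive group with maximal torus $T^\vee$ and roots $\beta$. The reflection in $\beta$ permutes $\Omega$. By Lemma \ref{rigid}, it is the reflection $s_\alpha$ in a root of $G^\vee$, and $\beta$ is a multiple of $\alpha$. The weights $\nu$ and $\nu+\beta$ have equal length, so $\nu+\beta=s_\alpha\nu$ and $\beta=\pm\alpha$. A root subsystem of a simply laced system is closed. By the isomorphism theorem, there is an embedding $j\colon\mc H'\to G^\vee$ that is the identity on $T^\vee$. The elements $h\in\mc H'$ and $r(j(h))$ have the same set of eigenvalues.

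\emph{The components.} The normal subgroup $\mc H^1=\mc H^0Z_{\mc H}(\mc T)$ lies in $\mc H'$. Its index in $\mc H$ is at most $n!$, since $N_{\mc H}(\mc T)/Z_{\mc H}(\mc T)$ permutes the $R_\nu$ faithfully. The semisimple part of an element outside $\mc H^1$ normalizes a conjugate of $\mc T$ and permutes its weight spaces non-trivially. So that element has two eigenvalues whose ratio is a non-trivial root of unity of order at most $n$.

There are only finitely many Galois extensions of $L$ of degree at most $n!$ unramified outside $S$. Choose $\Sigma$ so that in each non-trivial one, some $w\in\Sigma$ does not split completely. For $w\in\Sigma$ the class $s_w(c)$ is generic, so $R(\Fr_w)\in\mc H^1$ by (1). Hence $\mc H=\mc H^1$.

Put $\rho=j\circ R$. No coset $y\mc T$ consists of non-generic elements, because $\mc T$ contains $\xi$. So the non-generic locus contains no component of $\mc H$, and its preimage in $\tG_S$ is closed and nowhere dense. The last assertion follows from \eqref{contain}.
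\endproof

\subsection{Interpolation}
Now let $G$ be compact at all real places. Put $\mc X=G(F)\backslash G(\A_F^\infty)/K^\ell$. Let $\bT$ be the closure of the image of $\TT$ acting on the continuous functions $C(\mc X,\mc O)$. Equivalently, $\bT$ is the inverse limit of the images of $\TT$ acting on $C(\mc X/K_\ell,\mc O/\ell^m)$. It is a compact metrizable ring. The eigensystem of any automorphic representation of level $K^\ell$ extends continuously to $\bT$.

\begin{thm}\label{definite}
If $S$ is large enough in terms of $G$, $K^\ell$, $\ell$ and $\iota$, then every continuous eigensystem $c_0\colon\bT\to\Qlb$ has a Galois representation outside $S$.
\end{thm}

Fix a real place $\tau_0$, a small stable type $(U,\psi)$ at $u$, and a small subgroup $U_\ell=U\times U^u\subset G(F\otimes\Q_\ell)$. Then $\mc X$ is a finite union of free $U_\ell$-orbits. Let $\mc E$ be the set of eigensystems of automorphic representations $\pi$ of level $K^\ell$ such that $\pi_u$ contains $\psi$, the highest weight $\lambda_{\tau_0}$ is regular, and $2(\lambda_{\tau_0}+\varrho)$ is a generic cocharacter of $T^\vee$. Part (1) of the next lemma is a form of the density theorems of Emerton--Pa\v{s}k\=unas \cite{EP} and Fintzen--Shin \cite{FiS}.

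\begin{lemma}\label{dense}
\begin{enumerate}
\item An element of $\bT$ killed by every $c\in\mc E$ is zero.
\item Each $\Delta_w$ is a non-zero-divisor in $\bT$.
\end{enumerate}
\end{lemma}
\proof
(1) Consider the functions on $\mc X$ that, on each $U_\ell$-orbit, are $\psi$ times a matrix coefficient of $V_\lambda$. They form a space of algebraic modular forms, on which $\TT$ acts semisimply. For $\lambda$ as above its eigensystems lie in $\mc E$; the conditions on $\lambda$ are unaffected by duality. So it suffices to show that the matrix coefficients of these $V_\lambda$ span a dense space of continuous functions on $U_\ell$.

Polynomials are dense. Choose a regular dominant weight $\kappa$ with $\kappa_{\tau_0}$ generic, and let $h$ be its highest weight matrix coefficient, with $h(1)=1$. We may assume that $U_\ell$ was chosen so small that $h\equiv1\bmod\ell$ on it. A polynomial $f$ is then the uniform limit of the $fh^{\ell^m}$. These are sums of matrix coefficients with highest weights at bounded distance from $\ell^m\kappa$, and such weights are allowed for large $m$.

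(2) Shrink $U_\ell$ to a uniform pro-$\ell$ group, and put $U_m=U_\ell^{\ell^m}$ and $A_m=C(\mc X/U_m,\Qlb)$. For $h$ in the spherical Hecke algebra at $w$, we have $\tr(h\mid A_m)=h(1)\dim A_m$ for large $m$. Indeed, only finitely many elements of $G(F)$ contribute to the trace, and for large $m$ only the identity does. So the Satake parameters in $A_m$ equidistribute for the Plancherel measure. That measure is absolutely continuous, so it gives measure zero to the closed set $\Delta=0$. Hence
\[
\dim\ker(\Delta_w\mid A_m)=o([U_\ell:U_m]).
\]
On the other hand, a non-zero $t\in\bT$ is a non-zero endomorphism of the dual of $C(\mc X,\mc O)$. This dual is finite free over the noetherian domain $\mc O[[U_\ell]]$, so the cokernel of $t$ has smaller rank. Harris's theorem on the growth of coinvariants \cite[Theorem 2.1]{BLLS} shows that $t$ has rank at least $(1-o(1))[U_\ell:U_m]$ on $A_m$. Therefore $\Delta_wt\ne0$.
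\endproof

\begin{proof}[Proof of Theorem \ref{definite}]
Let $G'$ be an inner form that is Hermitian at $\tau_0$, compact at the other real places, and equal to $G$ at the finite places other than $u$. Take $S$ as in Proposition \ref{ES} for $G'$, and $\Sigma$ as in Proposition \ref{recognize}.

Let $c\in\mc E$ have weight $\lambda$. By Proposition \ref{transfer}, $c$ occurs in the cuspidal spectrum of $G'$ with \emph{every} discrete series of infinitesimal character $\lambda+\varrho$. Let $R_0$ be the semisimplification of the generalized $c$-eigenspace in $H^d_c$ of the Shimura variety of $G'$, with the corresponding coefficients and small level at $\ell$. By \cite{DLLZ,LLZ}, this cohomology is de Rham. Its Hodge--Tate weights are given, Hecke-equivariantly, by the dual BGG decomposition. The summands of that decomposition are indexed by $\Omega$, and each receives a contribution from one of the discrete series \cite{Har}. So the weights of $R_0$, at the embedding given by $\tau_0$ and $\iota$, include
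\[
\tfrac d2+\langle\nu,\eta\rangle\qquad(\nu\in\Omega),
\]
where $\eta=\pm(\lambda_{\tau_0}+\varrho)$. Put $R=R_0\otimes z^{-d}$. Twice the Hodge--Tate cocharacter of $R_0\oplus\chi$ lifts to the monodromy group of $R_0\oplus z$. This gives condition (2) of Proposition \ref{recognize}, with $\xi=2\eta$. Condition (1) is Proposition \ref{ES}. We obtain a homomorphism $\rho_c$ for every $c$ in
\[
\mc E^\circ=\{c\in\mc E:c(\Delta_w)\ne0\text{ for all }w\in\Sigma\}.
\]

By Lemma \ref{dense}, the map $\bT\to\prod_{c\in\mc E^\circ}\Qlb$ is injective. As $\bT$ is compact, it is a homeomorphism onto a closed subset. For an irreducible character $f$ of $G^\vee$, put $\Theta_f(\gamma)=(f(\rho_c(\gamma)))_c$. Given finitely many $c$, the elements $\pm\Fr_w$ at which all these $\rho_c$ are generic are dense in $\tG_S$. At such an element, the corresponding coordinates of $\Theta_f$ are those of $\pm f_w$. By compactness, $\Theta_f$ is a continuous function $\tG_S\to\bT$. For \emph{every} $w\in\mc P_S$, the element $\Delta_w\cdot(\Theta_f(\Fr_w)-f_w)$ is killed by all $c\in\mc E^\circ$. So $\Theta_f(\Fr_w)=f_w$ by Lemma \ref{dense}.

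It remains to specialize at $c_0$. Let $B$ be the ring of conjugation-invariant functions on the affine $\Qlb$-scheme $\mr{Hom}(\tG_S,G^\vee)$ of abstract homomorphisms. Let $B_0\subset B$ be the subalgebra generated by the functions $\rho\mapsto f(\rho(\gamma))$. By Vinberg's finiteness theorem \cite{Vin}, $B$ is integral over $B_0$. The relations in $B_0$ are defined over $\Q$. They hold for all the $\rho_c$, and so hold among the $\Theta_f(\gamma)$. Thus $c_0$ defines a character of $B_0$, which extends to $B$. By V.~Lafforgue's theorem \cite[Theorem 4.5]{BHKT}, this character comes from a semisimple homomorphism $\rho\colon\tG_S\to G^\vee(\Qlb)$, and $f\circ\rho=c_0\circ\Theta_f$ for all $f$. The semisimple representation $r\circ\rho$ has continuous trace, so it is continuous. Since $r$ is faithful, $\rho$ is continuous. Its values at $-1$ and at $\Fr_w$ are as required, because characters separate semisimple classes.
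\end{proof}

\section{Hasse invariants and the proof of Theorem \ref{hermitian}}\label{sec:coh}

If $G$ is compact at all real places, Theorem \ref{hermitian} is contained in Theorem \ref{definite}. So suppose that it is not. The idea of moving higher coherent cohomology into degree zero by means of Hasse invariants is due to Scholze \cite{Sch}, Boxer \cite{Box}, Goldring--Koskivirta \cite{GK} and Pilloni--Stroh \cite{PS}. Their Hasse invariants come from abelian varieties. We obtain ours from a semiampleness theorem, and use them also to impose a stable type. For a different approach to exceptional Shimura varieties at infinite level, when they are proper and $\ell$ is large, see \cite{Par}.

We work over $C=\mathbb C_\ell$. Let $d_X$ be the dimension of $X_K$, let $X_K^*$ be the minimal compactification, and put $\tX=\varprojlim_{K_\ell}X_{K^\ell K_\ell}$. We need two known facts, both valid for arbitrary Shimura varieties.
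\begin{itemize}
\item[(H1)] There is a $K_\ell$-equivariant period map $\pHT\colon\tX\to\Fl$ to the flag variety, invariant under Hecke correspondences away from $\ell$. On $\tX$, the canonical extension of an automorphic bundle is, Hecke-equivariantly, the pullback of a homogeneous bundle on $\Fl$ (\cite[\S4.4]{BP}, \cite{RC}). The logarithmic canonical bundle $\omega$, which descends to an ample bundle on $X_K^*$, corresponds to the anticanonical bundle $\mc O(1)$ of $\Fl$.
\item[(H2)] The bundle $\mc V^{\mr{sub}}$ has no higher direct images on $X_K^*$ \cite[\S4.2]{Lan}. We write $\mc V^{\mr{cusp}}$ for its direct image.
\end{itemize}

\begin{prop}\label{hasse}
Let $\phi_0,\dots,\phi_N\in H^0(\Fl,\mc O(k))$ have no common zero, where $k\ge1$. There are a level $K'=K^\ell K'_\ell$, an integer $a\ge1$, a real number $\theta<1$, and sections $h_i\in H^0(X^*_{K'},\omega^{ka})$ such that, at every point of $\tX$,
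\[
|h_i-\phi_i^a|\le\theta\max_j|\phi_j|^a .
\]
\end{prop}
\proof
The Berkovich space of $\tX$ is the inverse limit of the compact spaces $X_{K',E}$, where $K'_\ell$ shrinks and $E$ runs over finite extensions of $\Q_\ell$. Let $x$ be a point of this space. In a local trivialization of $\omega$, the value $\phi_i(x)$ lies in the completed algebraic closure of the residue field of $x$ and is Galois invariant. By the Ax--Sen--Tate theorem, it lies in the completed union of the residue fields at finite level. So there are local sections $\phi'_i$ at finite level with
\[
|\phi_i'-\phi_i|<|\ell|\max_j|\phi_j|
\]
at $x$, and hence on a neighbourhood of $x$. By compactness, some $X_{K',E}$ has a finite affinoid cover $\{Y_\alpha\}$ carrying such sections $\phi'_{i,\alpha}$. After subdividing, we may assume that on each $Y_\alpha$ one of them, say $e_\alpha$, has the largest absolute value everywhere. Then $|e_\alpha/e_\beta|=1$ on overlaps.

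By Raynaud's theory there is a normal projective model $\mathfrak X$ of $X_{K',E}$ over $\mc O_E$ on which the $Y_\alpha$ come from formal open subsets. The $e_\alpha$ generate a line bundle $\mc L$ on $\mathfrak X$ extending $\omega^k$. The $\phi'_{i,\alpha}$ agree modulo $\ell$, so they glue to sections $\bar\phi_i$ that generate $\mc L$ on the special fibre. On the generic fibre $\mc L$ is semiample, being pulled back from an ample bundle on $X^*_{K'}$.

Witaszek \cite{Wit} has proved that a line bundle on a proper scheme over an excellent base is relatively semiample if it is so on the characteristic zero part and on every fibre of positive characteristic. Hence $\mc L^b=g^*\mc A$ for some $b\ge1$, where $g\colon\mathfrak X\to\mathfrak Y$ is proper, $g_*\mc O_{\mathfrak X}=\mc O_{\mathfrak Y}$, and $\mc A$ is ample. The fibres of $g$ are geometrically connected. So on special fibres the finite part of its Stein factorization is a universal homeomorphism. It follows that, for $a=b\ell^m$ with $m$ large, $\bar\phi_i^a$ descends to the special fibre of $\mathfrak Y$. After increasing $m$, it lifts to $\mathfrak Y$ by Serre vanishing. These lifts are the required $h_i$, and $\theta$ is the absolute value of a uniformizer of $E$.
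\endproof

Fix a basis $\phi_0,\dots,\phi_N$ of $H^0(\Fl,\mc O(1))$, and give $\mc O(1)$ the metric with $\max_j|\phi_j|=1$. Give the other homogeneous bundles metrics coming from integral models, compatibly with twisting by $\mc O(1)$. We take $K_\ell$ small enough to preserve the metrics in use. By (H1), the automorphic bundles inherit metrics that are invariant under translations away from $\ell$. So $\TT$ acts with norm at most $1$ for the supremum norm over any inverse image under $\pHT$.

Let $u$ be the place above $\ell$ that corresponds, through $\iota$, to a non-compact real place. Then $G(F_u)$ acts faithfully on $\Fl$. The next lemma shows that, along a Zariski dense Hecke orbit, there are forms of any given type that are almost Hecke-invariant.

\begin{lemma}\label{peak}
Let $\psi$ be a smooth character of a small compact open subgroup $U\subset G(F_u)$. There are a point $y\in\tX(C)$ outside the boundary, with image $x\in\Fl(C)$, a section $\phi$ of some $\mc O(k)$, $k\ge1$, with $|\phi(x)|=1$, and finite-level sections $h^{(m)}$ of $\omega^{k\ell^m}$ such that:
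\begin{enumerate}
\item $U$ acts on $h^{(m)}$ through $\psi$;
\item $h^{(m)}/\phi^{\ell^m}\to1$ uniformly on $\pHT^{-1}(x)$ as $m\to\infty$.
\end{enumerate}
\end{lemma}
\proof
Put $U'=\ker\psi$. The condition $\mr{Stab}_U(x)\subset U'$ is open in $x$. We first find $y$ whose image satisfies it. Take $d_X$ sections $\phi'_i$ of $\mc O(1)$ whose coefficients are algebraically independent over $\Qlb$. They have finitely many common zeros. None of these lies on a proper subvariety defined over $\Qlb$, so each has trivial stabilizer in $G(F_u)$. Apply Proposition \ref{hasse} to the $\phi_i'$ together with the $\ell^e\phi_j$. The $d_X$ sections approximating powers of the $\phi_i'$ have a common zero on the projective variety $X^*_{K'}$. At a point $y$ above this zero, the inequality of that proposition forces $|\phi'_i(y)|\le|\ell|^e$ for all $i$. For large $e$, the point $\pHT(y)$ is therefore close to a common zero of the $\phi_i'$, and satisfies our open condition. We then move $y$ slightly, off the boundary.

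The compact sets $xU'$ and $x(U-U')$ are disjoint. Choose a linear form of absolute value $1$ on $xU$, and use it to define affine coordinates. Continuous functions on a compact subset of $C^N$ are uniform limits of polynomials. So there is a section $\phi^\circ$ of some $\mc O(k_0)$, $k_0\geq1$, with
\[
|\phi^\circ|=1\ \text{ on } xU',\qquad |\phi^\circ|\le|\ell|\ \text{ on } x(U-U').
\]
Apply Proposition \ref{hasse} to $\phi^\circ$ and the $\ell\phi_j^{k_0}$. We obtain a form $h$ with $|h/(\phi^\circ)^a-1|\le\theta$ above $xU'$, and $|h|\le|\ell|$ above $x(U-U')$.

Let $U''\subset U'$ be an open subgroup fixing $h$. Let $h'$ and $\phi$ be the products of the translates of $h$ and of $(\phi^\circ)^a$ by a set of representatives for $U'/U''$. Then $h'$ is fixed by $U'$. Above $x$ we have $|h'/\phi-1|\le\theta$, and $|g\cdot h'|\le|\ell|$ for $g\in U-U'$. Now take
\[
h^{(m)}=\sum_{g\in U/U'}\psi(g)^{-1}\,(g\cdot h')^{\ell^m}.\qedhere
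\]
\endproof

\begin{proof}[Proof of Theorem \ref{hermitian}]
Let $G^c$ be an inner form that is compact at infinity and equal to $G$ at the finite places other than $u$. Let $\bT$ and $S$ be as in Theorem \ref{definite} for $G^c$ and $K^\ell$. Let $c$ be an eigensystem in $H^i(X_K,\mc V^{\mr{sub}})$. This space is defined over a number field, so $c$ takes values in a finite extension of $\Q_\ell$. It suffices to prove the following: if a sequence $t_j\in\TT$ tends to $0$ in $\bT$, then $c(t_j)\to0$. For then $c$ extends continuously to $\bT$, and Theorem \ref{definite} applies. Fix such a sequence.

\emph{Step 1: cusp forms with a stable type.} Fix an irreducible automorphic bundle $\mc W$. For large $m$, the sections of $\mc W^{\mr{cusp}}\otimes\omega^m$ are cusp forms that generate good holomorphic discrete series at infinity \cite{Har}, and $\TT$ acts semisimply on them. Suppose that $f$ is such a section, of level $K^\ell$ away from $\ell$, which transforms by a stable type at $u$. By Proposition \ref{transfer}, all eigensystems occurring in $f$ extend continuously to $\bT$. So $t_jf\to0$.

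\emph{Step 2: all cusp forms.} Let $f$ be a section of any $\mc W^{\mr{cusp}}$, at any level $K^\ell K'_\ell$. By Lemma \ref{types}, there is a stable type $(U,\psi)$ with $U$ fixing $f$. Take $y$, $\phi$ and $h^{(m)}$ from Lemma \ref{peak}. Lift $y$ to the full tower, and let $\|\cdot\|_y$ be the supremum over its orbit under the finite ad\`eles away from $\ell$. This orbit lies above $x$. By weak approximation at $\ell\infty$, it is Zariski dense in the Shimura variety. So $\|\cdot\|_y$ is a norm on the finite-dimensional space of cusp forms containing $\TT f$.

The section $\phi$ is invariant under translations away from $\ell$. Hence, for every $t\in\TT$,
\[
\bigl\|\phi^{-\ell^m}\,t(fh^{(m)})-tf\bigr\|_y\le\|f\|_y\cdot\bigl\|h^{(m)}/\phi^{\ell^m}-1\bigr\|_y .
\]
The right side is independent of $t$ and tends to $0$ as $m\to\infty$. For each large $m$, Step 1 gives $t_j(fh^{(m)})\to0$. Therefore $t_jf\to0$.

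\emph{Step 3: higher cohomology.} Apply Proposition \ref{hasse} to the basis $\phi_0,\dots,\phi_N$. We may replace $K$ by $K'$, since $c$ persists at deeper level. The $h_i$ have no common zero and $\omega$ is ample, so they define a finite map $X^*_K\to\mathbf P^N$. The sets
\[
Y_i=\{|h_{i'}|\le|h_i|\text{ for all }i'\}
\]
therefore form an affinoid cover of $X_K^*$. On $\tX$ the set $Y_i$ is defined by $|\phi_i|=1$, so it is stable under the Hecke correspondences. By (H2), $H^*(X_K,\mc V^{\mr{sub}})$ is computed, compatibly with $\TT$, by the \v Cech complex of the spaces $H^0(Y_I,\mc V^{\mr{cusp}})$, where $Y_I=\bigcap_{i\in I}Y_i$. These are Banach spaces for the supremum norm, being spaces of sections of $\mc V^{\mr{sub}}$ on quasi-compact open subsets of $X_K$.

Put $h_I=\prod_{i\in I}h_i$ and $\phi_I=\prod_{i\in I}\phi_i^a$. Then $Y_I$ is a Weierstrass domain in the affine variety $\{h_I\ne0\}$, so algebraic sections are dense in $H^0(Y_I,\mc V^{\mr{cusp}})$. An algebraic section $f$ can be written, for every large $m$, as $f_m/h_I^{\ell^m}$ with $f_m$ a cusp form. On $Y_I$ we have $(h_I/\phi_I)^{\ell^m}\to1$ uniformly, and $\phi_I$ is Hecke-invariant. So
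\[
tf-(tf_m)/h_I^{\ell^m}\longrightarrow0\qquad(m\to\infty),
\]
uniformly in $t\in\TT$. By Step 2, $t_jf\to0$. Since all $t_j$ have norm at most $1$, they tend to $0$ pointwise on the whole \v Cech complex. Its cohomology is finite-dimensional, so the coboundaries are closed. Applying the $t_j$ to a cocycle representing an eigenclass, we get $c(t_j)\to0$.

This proves the theorem for coherent cohomology. Every eigensystem in $H^i_c(\Sh_K,V_\lambda)$ occurs in some $H^{i'}(X_K,\mc V^{\mr{sub}})$, by the dual BGG decomposition \cite{LLZ}. Finally, Poincar\'e duality exchanges $H^*$ and $H^*_c$ and inverts Satake parameters. So for $H^i(\Sh_K,V_\lambda)$ we compose with a Chevalley involution of $G^\vee$.
\end{proof}

\section{Proof of Theorem \ref{octonion}}\label{sec:oct}

The strategy is that of \cite{HLTT,Sch}. We realize many twists of $\pi$ in the boundary of a Shimura variety, and then separate the constituents. Here the separation has to be carried out inside $E_7$.

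Let $G$ be the adjoint group of type $E_7$ given by the Tits--Kantor--Koecher construction for $J$. It is Hermitian at every real place. It has a maximal parabolic $P=MN$ with $N\cong J$ and with Levi factor the similitude group $M$. Let $\vartheta\colon M\to\Gm$ be the similitude character, so that $P$ has modulus character $|\vartheta|^9$. The group $H^\vee$ is the derived group of the Levi subgroup $M^\vee\subset G^\vee$, and $\vartheta^\vee$ is a central cocharacter of $M^\vee$. Its weights on $r$ are $\pm1,\pm3$, so $\vartheta^\vee(-1)=\varepsilon$. Its weights on the Lie algebra of $G^\vee$ are $0,\pm2$. Write $s_v\in H^\vee$ for the Satake parameters of $\pi$.

\begin{lemma}\label{boundary}
There is an infinite arithmetic progression of odd integers $j$ with the following property. For each such $j$, and each Hecke character $\eta$ of $F$ of odd finite order, the eigensystem of $G$ with parameters
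\[
s_v\cdot\vartheta^\vee\bigl((\eta z^j)(\Fr_v)\bigr)
\]
has a Galois representation $\rho_{j,\eta}$ outside some finite set. For $\eta=1$, this set $S$ can be chosen independently of $j$.
\end{lemma}
\proof
Inflate to $M$ the algebraic representation for which $\pi$ is cohomological, and twist it at every real place by $\vartheta^k$. For all large even $k$, its highest weight $\lambda$ is dominant for $G$. So the twisted representation is $H^0(\mathfrak n,V_\lambda)$. The corresponding twist of $\pi$ by a power of $|\vartheta|$, further twisted by $\eta\circ\vartheta$, is cuspidal. It therefore contributes to the interior cohomology of $M$ with these coefficients.

The cohomology of the Borel--Serre stratum of $P$, with or without compact supports, is parabolically induced from that of $M$ with coefficients in $H^*(\mathfrak n,V_\lambda)$. This stratum is open in the boundary. So its interior cohomology is a subquotient of the boundary cohomology, and our induced eigensystem occurs in $H^*_c(\Sh_K,V_\lambda)$ or in $H^*(\Sh_K,V_\lambda)$; compare \cite[\S V.2]{Sch}. Its parameters are as stated, with $j=\pm2k\pm9$ for fixed signs. The level $K$ can be chosen independently of $k$. Now apply Theorem \ref{hermitian}.
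\endproof

Let $f$ run over the fundamental characters of $G^\vee$. For $s\in M^\vee$, write
\[
f(s\,\vartheta^\vee(t))=\sum_{|i|\le b}f_i(s)\,t^i,
\]
with one bound $b$ for all $f$. Let $\tG^\circ$ be the dense open subset of $\tG_S$ where $z$ is not a root of unity. Take $2b+1$ consecutive terms $j$ of the progression, and call the first $j_0$. On $\tG^\circ$, the equations
\[
f(\rho_{j,1}(\gamma))=\sum_ia_{f,i}(\gamma)\,z(\gamma)^{ij}
\]
form an invertible Vandermonde system. They define continuous functions $a_{f,i}$, with $a_{f,i}(\pm\Fr_v)=f_i(s_v)$.

Choose $\eta$ of odd prime order $N_0>2b$, ramified at some place outside $S$. Put $\rho'=\rho_{j_0,\eta}$, which is a representation of $\tG_{S'}$ for some $S'\supset S$. By density of the $\pm\Fr_v$,
\begin{equation}\label{twist}
f(\rho'(\gamma))=\sum_ia_{f,i}(\gamma)\,(\eta z^{j_0})(\gamma)^i
\end{equation}
for all $\gamma$ above $\tG^\circ$. Let $\Gamma_0$ be the kernel of $\tG_{S'}\to\tG_S$. If $\gamma_0\in\Gamma_0\cap\ker\eta$, then \eqref{twist} gives $\tr r\rho'(\gamma\gamma_0)=\tr r\rho'(\gamma)$ on a dense set, and so for all $\gamma$. Since $r\rho'$ is semisimple, $\rho'(\gamma_0)=1$.

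Now choose $\gamma_0\in\Gamma_0$ with $\zeta=\eta(\gamma_0)\ne1$, and put $g_0=\rho'(\gamma_0)$. The element $\gamma_0^{N_0}$ and all commutators with $\gamma_0$ lie in $\Gamma_0\cap\ker\eta$. So $g_0$ has finite order and commutes with the image of $\rho'$. Put $t_v=(\eta z^{j_0})(\Fr_v)$. By \eqref{twist}, for $v\notin S'$ and all integers $m$,
\begin{equation}\label{shift}
f\bigl(\rho'(\Fr_v)\,g_0^m\bigr)=f\bigl(s_v\,\vartheta^\vee(t_v\zeta^m)\bigr).
\end{equation}

Take each $s_v$ in $T^\vee$, and let $\pm\Fr_v$ tend to $1$ along a sequence. The case $m=0$ shows that $s_v\vartheta^\vee(\pm t_v)$ tends to $1$, since $T^\vee\to T^\vee/W$ is finite and its fibre through $1$ is a single point. The case $m=1$ then shows that $g_0$ is conjugate to $\vartheta^\vee(\zeta)$. We may assume that they are equal. As $N_0$ is odd and $G^\vee$ is simply connected, the centralizer of $\vartheta^\vee(\zeta)$ is $M^\vee$. So $\rho'$ takes values in $M^\vee$, and we can define a homomorphism
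\[
\rho=\rho'\cdot\vartheta^\vee(\eta z^{j_0})^{-1}\colon\ \tG_{S'}\to M^\vee(\Qlb).
\]
Since $j_0$ is odd, $\rho(-1)=1$, and $\rho$ is a representation of $\Gamma_{S'}$.

Let $s'_v\in T^\vee$ be $M^\vee$-conjugate to the semisimple part of $\rho(\Fr_v)$. By \eqref{shift}, the Laurent polynomials $f(s_v'\vartheta^\vee(t))$ and $f(s_v\vartheta^\vee(t))$ agree at $N_0>2b$ values of $t$, so they are equal. Hence a single element of $W$ carries $s'_v\vartheta^\vee(t)$ to $s_v\vartheta^\vee(t)$ for infinitely many $t$. That element fixes $\vartheta^\vee$, so it lies in the Weyl group of $M^\vee$, and it carries $s'_v$ to $s_v$. In particular, all Frobenius elements have trivial image in $M^\vee/H^\vee\cong\Gm$. By Chebotarev's theorem, $\rho$ takes values in $H^\vee$. The groups $H^\vee$ and $M^\vee$ have the same Weyl group, so $s_v'$ and $s_v$ are $H^\vee$-conjugate for all $v\notin S'$. We take $\rho_{\pi,\iota}=\rho$. \qed

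\end{document}
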